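\documentclass[reqno]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsfonts}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\NI}{{\noindent}}
\newcommand{\QED}{\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{thm}[theorem]{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Compact Complex Surfaces and Bach-Flat K\"ahler Metrics]
{Compact Complex Surfaces and Bach-Flat K\"ahler Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{Key words: Calabi functional, extremal K\"ahler metrics, Bach tensor,
conformally Einstein metrics.}
\thanks{2020 Mathematics Subject Classification: 53C25, 53C55, 14J26}

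\begin{abstract}
We complete the classification of compact Bach-flat K\"ahler surfaces, that is,
of the critical points of the Calabi functional when the K\"ahler class is
allowed to vary. Such a metric is K\"ahler-Einstein, or scalar-flat, or conformal
to the Page or Chen-LeBrun-Weber metric, or it is one explicit metric on a
decomposable ruled surface. This settles the case left open by LeBrun, in which
the scalar curvature changes sign. It also extends the Derdzinski-Maschler
classification of compact conformally Einstein K\"ahler manifolds to all
surfaces. The main tool is a relation between the scalar curvature and the
weights of its Hamiltonian vector field at a fixed point, which we show to be
incompatible with the presence of a blow-up when the sign changes.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,J)$ be a compact connected complex surface of K\"ahler type. The extremal
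metrics of Calabi \cite{ca1} are the critical points of $\int s^2\,dv$ among the
K\"ahler metrics in one cohomology class, where $s$ is the scalar curvature. Shu
\cite{shu} has shown that every deformation class of such surfaces contains a
surface with an extremal metric. These metrics come in families, since the
K\"ahler class can be moved. To obtain a metric that is canonical for the surface
itself, one asks for a critical point of $\int s^2\,dv$ among \emph{all} K\"ahler
metrics on $(M,J)$. These critical points are exactly the K\"ahler metrics whose
Bach tensor vanishes \cite{clw}. They are therefore also critical, among all
Riemannian metrics, for the $L^2$-norm of the Weyl curvature.

Derdzi\'nski \cite{de} found that if $g$ is K\"ahler and Bach-flat, then
$s^{-2}g$ is Einstein wherever $s\neq0$. If $s$ is constant, then $g$ is
K\"ahler-Einstein or scalar-flat. If $s$ is nonconstant and has no zero, LeBrun
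\cite{le1} proved that $s^{-2}g$ is homothetic to the metric of Page \cite{pa} or
to that of Chen, LeBrun and Weber \cite{clw}. The remaining case is studied in
LeBrun's paper \cite{le2}. There $s$ changes sign along a connected hypersurface,
$M$ is ruled, and the two sides of the hypersurface are complete
Poincar\'e-Einstein manifolds. Examples on minimal ruled surfaces are due to Hwang
and Simanca \cite{hs} and to T\o nnesen-Friedman \cite{tf}. The case was left
unclassified in \cite{le2}, and to our knowledge it has not been decided whether
it occurs on any blown-up ruled surface. We prove that the known examples are the
only ones.

\smallskip

\NI{\bf Main Theorem} A K\"ahler metric $g$ on a compact connected complex
surface $M$ is Bach-flat if and only if, up to scale and biholomorphic isometry,
one of the following holds.
\begin{enumerate}
\item $g$ is K\"ahler-Einstein.
\item $g$ is scalar-flat.
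\item $M$ is the blow-up of $\p_2$ at one or two distinct points, and $g$ is
conformal to the Page metric or the Chen-LeBrun-Weber metric, respectively.
\item $M=\p(\OO\oplus\LL)$, where $\LL$ is a holomorphic line bundle over a
compact Riemann surface $\Sigma$ with $\deg\LL>\max(0,\chi(\Sigma))$, and $g$ is
the metric $g_\LL$ of Section 3. There is exactly one such metric for each $\LL$.
\end{enumerate}

\smallskip

We prove somewhat more. Derdzinski and Maschler \cite{dm} classified the compact
K\"ahler manifolds carrying a nonconstant function $\tau$ such that $\tau^{-2}g$
is Einstein where $\tau\neq0$. Their result covers complex dimension at least
three, and covers surfaces under the extra hypothesis
$d\tau\wedge d\Delta\tau=0$. Theorem \ref{scales} treats all surfaces, and shows
that the Chen-LeBrun-Weber metric is the only new case.

The proof studies the Killing field $J\nabla\tau$. In Section 2 we see that the
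Einstein equation expresses the sum of its two weights at a fixed point as an
explicit function of the value of $\tau$ there. Along a chain of invariant
rational curves the weights also satisfy a recursion with integer coefficients.
When $\tau$ changes sign, these two facts leave very few possible chains.
Restrictions on fixed points play a similar role in the classification of
Hermitian gravitational instantons by Biquard and Gauduchon \cite{bg} and by Li
\cite{li}. In Section 3 we construct the metrics $g_\LL$. They are not new
\cite{hs,tf,dm}, but we need them in a form that gives uniqueness.

In Section 4 we proceed according to the set on which $\tau$ is minimal. The main
difficulty is the case where this set is a point. We show that $M$ is then toric,
and that a smooth fibre of a ruling passes through the point. Donaldson's
integration by parts formula \cite{do} shows that the scalar curvature of an
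extremal metric cannot have a strict minimum there. When the set is a curve, the
Duistermaat-Heckman formula excludes all singular fibres. At the end of Section 4
we treat surfaces with odd first Betti number, and we show that the blow-up of
$\p_2$ at nine points gives the only deformation class of rational surfaces with
no Bach-flat K\"ahler metric.

\section{Conformally Einstein K\"ahler surfaces}

In this section we derive the relation at the fixed points and its consequences
for chains of rational curves. We then prove a lemma on toric surfaces. We write
$r$, $\rho$ and $\omega$ for the Ricci tensor, the Ricci form and the K\"ahler
form, and we put $\Delta=\operatorname{tr}\nabla d$. All surfaces are connected.

\subsection{Properties of Einstein scales}

\begin{defn}
An Einstein scale on a K\"ahler surface $(M,J,g)$ is a nonconstant smooth
function $\tau$ such that
\begin{equation}\label{ein}
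\nabla d\tau+\tfrac12\tau\, r=\lambda g,\qquad
\lambda=\tfrac14\left(\Delta\tau+\tfrac12\tau s\right).
\end{equation}
\end{defn}

On the set $\{\tau\neq0\}$, this equation says that $\tau^{-2}g$ is Einstein.

\begin{thm}(Derdzi\'nski \cite{de}; see also \cite{le2})\label{derd}
A K\"ahler surface is Bach-flat if and only if $\tau=s$ satisfies \eqref{ein}.
\end{thm}

The next two lemmas are essentially contained in \cite{de,dm,le2}. We include the
short proofs.

\begin{lemma}\label{const}
Let $\tau$ be an Einstein scale on a K\"ahler surface, compact or not. Then
$\xi=J\nabla\tau$ is a holomorphic Killing field, $s=c\tau$ for a constant $c$,
and
\begin{equation}\label{kappa}
\kappa:=c\tau^3+6\tau\Delta\tau-12|d\tau|^2
\end{equation}
is constant. If $\kappa=0$, then every zero of $\tau$ is a nondegenerate local
extremum, and $\tau$ does not change sign.
\end{lemma}

\NI{\it Proof.} By \eqref{ein} the Hessian of $\tau$ is $J$-invariant. Hence $\xi$
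is a holomorphic Killing field, and $d\Delta\tau=-2r(\nabla\tau,\cdot)$. The
divergence of \eqref{ein} reads
$$d\Delta\tau+\tfrac32 r(\nabla\tau,\cdot)+\tfrac14\tau\,ds
=\tfrac14d\Delta\tau+\tfrac18(\tau\,ds+s\,d\tau),$$
so $\tau\,ds=s\,d\tau$. On the connected dense open set $\{d\tau\neq0\}$, it
follows that $s/\tau$ extends smoothly across the zeros of $\tau$ and is
constant. Next, \eqref{ein} gives
$d|d\tau|^2=2\lambda\,d\tau+\frac12\tau\,d\Delta\tau$, and substituting this shows
that $d\kappa=0$.

Suppose $\kappa=0$ and $\tau(x)=0$. Then $d\tau=0$ and $\nabla d\tau=\lambda g$ at
$x$. A nonzero Killing field cannot vanish to second order, so $\lambda(x)\neq0$.
The zeros are therefore isolated, and their complement is connected. \QED

The constant $\kappa$ is the scalar curvature of $\tau^{-2}g$.

\begin{lemma}\label{sign}
If $M$ is compact and the Einstein scale $\tau$ has a zero, then $\kappa<0$. In
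particular, $0$ is a regular value and $\tau$ changes sign.
\end{lemma}

\NI{\it Proof.} At a zero we have $\kappa=-12|d\tau|^2$. Suppose $\kappa=0$. We may
assume $\tau\geq0$. The set of local minima of a moment map is connected
\cite{at}, so $\tau$ has a single zero $x$. Inversion in normal coordinates at $x$
shows that the Ricci-flat metric $\tau^{-2}g$ on $M\setminus\{x\}$ is complete and
asymptotic to the Euclidean metric of $\R^4$. By the equality case of the
Bishop-Gromov inequality it is isometric to $\R^4$. Then $M$ is homeomorphic to
$S^4$, which is not K\"ahler. \QED

For the rest of this subsection and in Section 2.2, $M$ is compact and $\tau$ is
an Einstein scale with a zero. We multiply $\tau$ by a nonzero constant so that
$c\in\{0,1\}$, and we put
$$K=-\kappa>0,\qquad t_-=\min\tau<0<t_+=\max\tau,\qquad
\phi(t)=-\frac{K+ct^3}{12\,t}.$$
At a critical point of $\tau$ the Hessian is a Hermitian form. Its two
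eigenvalues are the \emph{weights} of $\xi$ at that point.

\begin{lemma}\label{weights}\
\begin{enumerate}
\item The sum of the weights at a critical point $x$ is $\phi(\tau(x))$.
\item On $[t_-,0)$ the function $\phi$ is positive and strictly increasing. On
$(0,\infty)$ the function $-\phi$ is positive and strictly convex, and it is
strictly decreasing if $c=0$.
\item Let $S$ be a curve of critical points with weights $0,a$, on which
$\tau=t$. Then
$$c_1(M)\cdot S=\frac{4a+ct^2}{4t}\cdot\frac{\operatorname{area}(S)}{2\pi}.$$
\end{enumerate}
\end{lemma}

\NI{\it Proof.} At a critical point $\Delta\tau$ is twice the sum of the weights,
so (1) follows from \eqref{kappa}. The weights at the minimum are nonnegative and
not both zero, so $\phi(t_-)>0$. For $t<0$ we have
$\phi'(t)=(K-2ct^3)/12t^2>0$. The rest of (2) is clear. In (3), the Hessian
vanishes on $TS$. By \eqref{ein}, the restriction of $\rho$ to $S$ is then
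$2\lambda/t=(4a+ct^2)/4t$ times the area form. \QED

We write $\phi_\pm=|\phi(t_\pm)|$.

\subsection{Chains of rational curves}\

We recall the standard description of the flow of $\xi$; see \cite{at,ka,ow}.
The sets $M_\pm=\tau^{-1}(t_\pm)$ are connected, and each is a point or a smooth
curve. The other critical points are finitely many \emph{saddles}, at which the
weights have opposite signs. We call a saddle \emph{negative} or \emph{positive}
according to the sign of $\tau$ there.

The closure $T$ of the flow of $\xi$ is a torus of dimension $1$ or $2$. In
dimension $2$ it makes $M$ toric. In dimension $1$ we replace $(g,\tau)$ by
$(ag,a^{-1}\tau)$, for a suitable $a>0$, so that the flow has minimal period
$2\pi$. This does not change $c$. The weights at each fixed point are then coprime
integers, and along a fixed curve they are $0$ and $\pm1$.

Following the gradient flow of $\tau$ down and up from a saddle, we obtain a
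\emph{chain} of invariant rational curves $E_1,\dots,E_l$ leading from $M_-$ to
$M_+$. Consecutive curves $E_j$, $E_{j+1}$ meet at a saddle $x_j$, and every
saddle lies on exactly one chain. The \emph{weight} $m_j>0$ of $E_j$ is the speed
at which $\xi$ rotates it. The weights at $x_j$ are $-m_j$ and $m_{j+1}$, so
\begin{equation}\label{step}
m_{j+1}-m_j=\phi(\tau(x_j)).
\end{equation}
Thus the weights increase at negative saddles and decrease at positive ones. The
curve $E_j$ is smooth, except possibly at an isolated extremum of $\tau$ when $T$
is a circle and $m_j=1$. If $T$ is a circle and $m_1>1$, then $M_-$ is a point,
$m_1$ is one of its weights, and $E_1$ is the corresponding coordinate axis there.
The same holds for $E_l$ at $M_+$.

Let $E$ be a smooth invariant sphere of weight $m>0$, going up from a critical
point $x$ to a critical point $y$. Localization of $c_1(M)\cdot E$ gives
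\begin{equation}\label{loc}
\phi(\tau(x))-\phi(\tau(y))=m\,(2+E^2).
\end{equation}
We put $e_j=-E_j^2$. Then \eqref{step} and \eqref{loc} give
\begin{equation}\label{rec}
m_{j-1}+m_{j+1}=e_jm_j\qquad(1<j<l).
\end{equation}

When $T$ is a circle, let $2\pi V(t)$ be the area of the reduced surface
$\tau^{-1}(t)/T$. By the Duistermaat-Heckman theorem \cite{ka}, $V$ is continuous,
piecewise affine, and positive on $(t_-,t_+)$. Its slope drops by $1/mm'$ at each
saddle with weights $-m,m'$. If $M_\pm$ is a point with weights $a,a'$, then
$V(t)=|t-t_\pm|/aa'$ near $t_\pm$. If $M_\pm$ is a curve, then $2\pi V(t_\pm)$ is
its area and $V'(t_\pm)=\pm M_\pm^2$.

\begin{lemma}\label{shape}
Suppose a chain has exactly $b\geq1$ negative saddles. Put $d=m_b$, $p=m_l$, and
let $i=l-b-1$ be the number of its positive saddles.
\begin{enumerate}
\item Each smooth $E_j$ with $j\leq b$ has $e_j\geq3$. Moreover
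$m_{b+1}\geq2d+\phi_-$, and this inequality is strict if $b\geq2$.
\item We have $i\leq2$ and $m_{b+1}=p+id$. If $i\geq1$, then $e_{b+1}=1$. If
$i=2$, then $e_{b+2}=2$, $c=1$, and $\phi=-d$ at both positive saddles.
\item We have $\phi_-\leq p$ and $d<\phi_+$.
\end{enumerate}
\end{lemma}

\NI{\it Proof.} For $j\leq b$, both ends of $E_j$ lie in the range where $\phi$ is
increasing. So \eqref{loc} gives $e_j>2$ when $E_j$ is smooth. If $b\geq2$, then
$$m_{b+1}\geq3m_b-m_{b-1}=2d+\phi(\tau(x_{b-1}))>2d+\phi_-.$$
If $b=1$ and $E_1$ is smooth, then
$m_2-m_1=\phi_-+(e_1-2)m_1\geq\phi_-+m_1$. If $b=1$ and $E_1$ is singular, then
$m_1=1$ and $m_2-m_1$ is an integer larger than the integer $\phi_-$. This gives
the same inequality, and proves (1).

Suppose $i\geq1$. Both $m_b$ and $m_{b+2}$ are smaller than $m_{b+1}$, so
\eqref{rec} forces $e_{b+1}=1$. Hence $m_{b+2}=m_{b+1}-d$, and this is larger
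than $d$ by (1).

Suppose $i\geq2$. Then $m_{b+2}<m_{b+1}<2m_{b+2}$ and $0<m_{b+3}<m_{b+2}$, so
\eqref{rec} forces $e_{b+2}=2$. Hence $m_{b+3}=m_{b+2}-d$, and $\phi=-d$ at both
$x_{b+1}$ and $x_{b+2}$. By Lemma \ref{weights}(2) this requires $c=1$, and
\begin{equation}\label{beyond}
-\phi(t)>d\quad\text{for }t>\tau(x_{b+2}).
\end{equation}
If $i\geq3$, then $e_{b+3}\geq2$ because $m_{b+2}>m_{b+3}$. It follows that
$$-\phi(\tau(x_{b+3}))=m_{b+3}-m_{b+4}=d-(e_{b+3}-2)m_{b+3}\leq d,$$
contrary to \eqref{beyond}. This proves (2).

By (1) and (2),
\begin{equation}\label{top}
p\geq(2-i)d+\phi_-\geq\phi_-.
\end{equation}
If $i\leq1$, this gives $d<p\leq\phi_+$. If $i=2$, then $d<\phi_+$ by
\eqref{beyond}. \QED

When $T$ is a circle, we call a chain \emph{free} if $m_1=m_l=1$.

\begin{cor}\label{free}
A free chain has weights $(1,3,2,1)$. If one exists, then $c=1$, $M_-$ is a curve,
and $M_+$ is a point.
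\end{cor}

\NI{\it Proof.} The weights cannot decrease from $m_1=1$, so $b\geq1$. Since
$p=1$, equality holds throughout \eqref{top}. Hence $i=2$, $\phi_-=1$, $b=1$ and
$d=1$. The weights at $M_-$ are thus $0$ and $1$. Finally $\phi_+>d=1$, so $M_+$
is not a curve. \QED

\subsection{Toric surfaces with a smooth invariant fibre}\

Consider a toric K\"ahler surface with moment polygon $P$. Let $d\sigma$ be the
measure on $\partial P$ for which a primitive lattice vector along an edge has
length one. Donaldson \cite{do} shows that, for smooth functions $u$ on $P$,
$$2\int_{\partial P}u\,d\sigma-\int_Psu\,dx\,dy=\int_P\sum H^{ij}u_{ij}\,dx\,dy,$$
where $(H^{ij})$ is the Gram matrix of the generators of the torus action. By
approximation,
\begin{equation}\label{don}
\int_Psu\,dx\,dy\leq2\int_{\partial P}u\,d\sigma
\qquad\text{for all continuous convex }u.
\end{equation}
The choice $u=1$ in the identity shows that $s$ cannot vanish identically.

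\begin{lemma}\label{zerocurve}
Suppose that $s$ is an affine function on $P$. Let $F$ be an edge whose curve has
self-intersection $0$. Then $s$ does not have a strict minimum at a vertex of $F$.
\end{lemma}

\NI{\it Proof.} The two edges adjacent to $F$ have opposite normals. So in
suitable integral affine coordinates
$$P=\{0\leq x\leq f,\ 0\leq y\leq\beta(x)\},\qquad F=P\cap\{y=0\},$$
where $\beta$ is positive, concave and piecewise affine. The function
$u=y-\beta(x)/2$ is convex, and its integral over each vertical segment of $P$ is
zero. On $F$ we have $u=-\beta/2$ and $d\sigma=dx$. On each upper edge we have
$u=\beta/2$ and $d\sigma=dx/m$ for an integer $m\geq1$. Hence
$\int_{\partial P}u\,d\sigma\leq0$, and \eqref{don} gives
$$\frac{\partial s}{\partial y}\cdot\frac1{12}\int_0^f\beta^3\,dx
=\int_Psu\,dx\,dy\leq0.$$
So $s$ does not increase along the vertical edges as they leave $F$. \QED

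\section{A construction of ruled surfaces with Bach-flat metrics}

In this section we construct the metrics $g_\LL$, together with their scalar-flat
analogues.

\subsection{The Calabi ansatz}\

Let $\Sigma$ be a compact Riemann surface with Euler number $\chi$, and let $\LL$
be a holomorphic line bundle of degree $k$ over it. Fix $c\in\{0,1\}$.

\begin{defn}
Admissible data consist of numbers $K>0$ and $t_-<0<t_+$, and an affine function
$V(t)=v+kt$ that is positive on $[t_-,t_+]$, such that
\begin{equation}\label{adm}
K+ct_\pm^3=\pm12\,t_\pm,\qquad
\chi\pm k=V(t_\pm)\,\frac{ct_\pm^2\mp4}{4t_\pm}.
\end{equation}
\end{defn}

Let $g_\Sigma$ be a metric on $\Sigma$ of constant curvature and area $2\pi$, with
area form $\omega_\Sigma$. Let $\theta$ be the connection form, on the unit circle
bundle of $\LL$, of a Hermitian metric with $d\theta=k\omega_\Sigma$. Given
admissible data, put
$$A(t)=\frac{Kv}{12}+\frac{Kk}{6}\,t+\chi t^2-\frac{cv}{6}\,t^3-\frac{ck}{12}\,t^4$$
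and
\begin{equation}\label{ansatz}
g=V g_\Sigma+\frac VA\,dt^2+\frac AV\,\theta^2,\qquad t_-<t<t_+.
\end{equation}

\begin{prop}\label{model}
The metric \eqref{ansatz} extends to a K\"ahler metric on $\p(\OO\oplus\LL)$. It
has $s=ct$, and $t$ is an Einstein scale. The sections $\{t=t_\pm\}$ have
self-intersection $\pm k$ and area $2\pi V(t_\pm)$, and the fibres have area
$2\pi(t_+-t_-)$.
\end{prop}

\NI{\it Proof.} Direct computation gives
\begin{equation}\label{ode}
A''=2\chi-ctV,\qquad 6tA'-12A=-(K+ct^3)V.
\end{equation}
Differentiate the second equation, and use the first to eliminate $A''$. By
\eqref{adm}, at $t=t_\pm$ we obtain
$$6A'=12t(\chi\pm k)-3ct^2V=\mp12V.$$
The second equation in \eqref{ode} then gives $A(t_\pm)=0$. It also gives
$(A/t^2)'=2\phi V/t^2$, with $\phi$ as in Section 2. Since $\phi(t_-)=1$, we have
$\phi>0$ on $[t_-,0)$, and clearly $\phi<0$ on $(0,t_+]$. Together with
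$A(0)=Kv/12>0$, this shows that $A>0$ on $(t_-,t_+)$.

Thus $\Theta=A/V$ is positive on $(t_-,t_+)$, with $\Theta(t_\pm)=0$ and
$\Theta'(t_\pm)=\mp2$. These are the conditions for the Calabi ansatz to extend
smoothly, with K\"ahler form $V\omega_\Sigma+dt\wedge\theta$ \cite{ca1,hsi}. For
this ansatz $s=(2\chi-A'')/V=ct$, and $Q:=\Delta t=A'/V$. The tensors $\nabla dt$
and $r$ are diagonal with respect to the vertical and horizontal planes, and their
vertical eigenvalues are $\Theta'/2$ and $-Q'/2$. Dividing the second equation in
\eqref{ode} by $V$ and differentiating gives $2\Theta'-tQ'=Q+\frac12ct^2$. So the
vertical eigenvalue of $\nabla dt+\frac12tr$ is a quarter of its trace, which is
\eqref{ein}. \QED

\subsection{The admissible data}

\begin{prop}\label{data}
For $c=1$, admissible data exist if and only if $k>\max(0,\chi)$, and they are
then unique. For $c=0$, they exist if and only if $k=0>\chi$, and the metric
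\eqref{ansatz} is then locally the product of a hyperbolic plane and a sphere of
opposite curvature.
\end{prop}

\NI{\it Proof.} Write $t_-=-x$ and $t_+=y$. If $c=0$, then $x=y=K/12$ and
$V(t_\pm)=-x(\chi\pm k)$. Comparing this with $V(t_+)-V(t_-)=2kx$ gives $k=0$, so
$V=-\chi x$ and $\chi<0$. Then $\Theta=x-t^2/x$, and the two factors have
curvatures $\pm1/x$.

Now let $c=1$. The first pair of equations in \eqref{adm} says that
$K=12x+x^3=12y-y^3$. In particular $y>x$. Put $a=x+y$ and $w=(y-x)/a\in(0,1)$. The
relation $x^3+y^3=12(y-x)$ is equivalent to the first of the formulas
$$a^2=\frac{48w}{1+3w^2},\qquad xy=\frac{12w(1-w^2)}{1+3w^2},$$
and the second follows from it. So $w$ determines $x$, $y$ and $K$. The equation
for $\chi-k$ reads
$$V(t_-)=\frac{4x(k-\chi)}{4+x^2},$$
which determines $V$ and forces $k>\chi$. Substituting $V(t_+)=V(t_-)+ka$ in the
equation for $\chi+k$ gives
$$\chi\,(4w+xy)=k\left(wxy+a^2w+\tfrac14x^2y^2-8\right).$$
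By the formulas for $a^2$ and $xy$, this is
\begin{equation}\label{w}
\chi=kR(w),\qquad R(w)=\frac{3w^4+6w^2-1}{2w(1+3w^2)}.
\end{equation}
We have
$$2R'(w)=\frac1{w^2}+\frac{9(1-w^2)^2}{(1+3w^2)^2}>0,$$
so $R$ maps $(0,1)$ bijectively onto $(-\infty,1)$. If $k\leq0$, then \eqref{w}
gives $\chi\geq k$, which is excluded. If $k>\max(0,\chi)$, then \eqref{w} has
exactly one solution, and the resulting $V$ is positive on $[t_-,t_+]$. \QED

\begin{defn}
For $\deg\LL>\max(0,\chi)$, we denote by $g_\LL$ the metric \eqref{ansatz} with
$c=1$.
\end{defn}

By Theorem \ref{derd} and Proposition \ref{model}, $g_\LL$ is Bach-flat.

\section{Compact complex surfaces and Bach-flat K\"ahler metrics}

In Sections 4.1 and 4.2, $M$ is a compact K\"ahler surface and $\tau$ is an
Einstein scale with a zero, normalized as in Section 2. The metric is extremal,
since the gradient of $s=c\tau$ is holomorphic.

\subsection{The minimum is a point}\

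We show that this case does not occur. The first step is to enlarge the symmetry
group.

\begin{lemma}\label{toric}
If $M_-$ is a point, then $T$ lies in a $2$-torus of Hamiltonian isometries.
\end{lemma}

\NI{\it Proof.} We may assume that $T$ is a circle. By an \emph{arm} we mean
either a chain, or a single invariant curve of weight greater than $1$ joining
$M_-$ to $M_+$. By Corollary \ref{free}, every arm has $m_1>1$ or $m_l>1$. At most
two arms have $m_1>1$, and at most two have $m_l>1$. We claim that there are at
most two arms in all.

This is clear if $M_+$ is a curve, since then $m_l=1$ for every arm. Otherwise let
$n,n'$ be the weights at $M_-$, and $-p,-p'$ those at $M_+$. Comparing the first
and last slopes of $V$ gives
\begin{equation}\label{dh1}
\sum_{\text{saddles}}\frac1{mm'}=\frac1{nn'}+\frac1{pp'}.
\end{equation}
A chain contributes at least $1/m_1m_l$ to the left side. To see this, choose
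integers $q_1,q_2$ with $q_2m_1-q_1m_2=1$, and define
$q_{j+1}=e_jq_j-q_{j-1}$. By \eqref{rec}, $q_{j+1}m_j-q_jm_{j+1}=1$ for all $j$.
So the contribution is $q_l/m_l-q_1/m_1$, a positive integer multiple of
$1/m_1m_l$.

Suppose there are three or more arms. Then one of them has $m_1=1$ and, say,
$m_l=p>1$. Another has $m_l=1$ and, say, $m_1=n>1$. These two are chains, and they
contribute at least $1/p+1/n$. So \eqref{dh1} forces $n'=p'=1$. But then there are
only two arms. This proves the claim.

Now blow up isolated extrema of the action repeatedly, until both extrema are
curves. The new saddles lie on the arms. The resulting surface is ruled over
$\p_1$ by the closures of the $\C^*$-orbits, and its singular fibres correspond to
arms \cite{ow}. It is therefore obtained from a Hirzebruch surface by blowing up
fixed points over at most two points of $\p_1$. Hence it is toric, and so is $M$.

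By a theorem of Calabi \cite{ca2}, the identity component of the isometry group of
an extremal metric is a maximal compact connected subgroup of the automorphism
group. It therefore has rank at least two, and $T$ lies in a $2$-torus of
holomorphic isometries. This torus is Hamiltonian because $b_1(M)=0$. \QED

\begin{prop}\label{point}
The set $M_-$ is not a point.
\end{prop}

\NI{\it Proof.} Suppose it is. By Lemma \ref{toric} the metric is toric. The
function $\tau$ is affine on the moment polygon $P$, and it has a strict minimum
at the vertex $M_-$. A toric metric is not scalar-flat, so $c=1$ and $s=\tau$.
Extremal metrics on $\p_2$ have constant scalar curvature, so $M\neq\p_2$. By
Lemma \ref{zerocurve}, it suffices to show that one of the two edges at $M_-$ has
self-intersection $0$.

Let $E_1,\dots,E_l$ and $E'_1,\dots,E'_{l'}$ be the two arcs of $\partial P$ going
from $M_-$ to $M_+$, with weights $m_j$ and $m'_j$. An arc with more than one edge
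is a chain. We have $\phi_-=m_1+m_1'$. If the first arc has no negative saddle,
then $\phi<0$ at the upper end of $E_1$. So \eqref{loc} gives
$m_1(2+E_1^2)>\phi_->m_1$, that is, $E_1^2\geq0$. The same applies to the second
arc.

Suppose that neither arc has a negative saddle. The Hodge index theorem gives
$E_1^2\,(E_1')^2\leq1$. If both numbers were $1$, the fan would have only three
rays and $M$ would be $\p_2$. So one of them is $0$, as required.

We may now assume that the first arc has $b\geq1$ negative saddles. If both arcs
have negative saddles, we choose the labels so that $m_l\geq m'_{l'}$. Let
$d,p,i$ be as in Lemma \ref{shape}. Let $E_{l+1}$ be the edge following $E_l$,
which is either $E'_{l'}$ or the edge $M_+$. Let $p'\geq0$ be its weight, so that
$\phi_+=p+p'$.

We have $p'\leq p$. This is clear if $M_+$ is an edge, or if both arcs have
negative saddles. In the remaining case the weights decrease along the second arc,
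and Lemma \ref{shape}(3) gives $p'\leq m_1'<\phi_-\leq p$.

Let $\nu_j$ be the primitive inward normal of $E_j$. We use the relations
$\nu_{j-1}+\nu_{j+1}=e_j\nu_j$ and the values of $e_{b+1},e_{b+2}$ from Lemma
\ref{shape}(2). They give
$$\nu_b+\nu_{l+1}=q\,\nu_l,\qquad
q=\begin{cases}e_l&\text{if }i=0,\\ e_l-1&\text{if }i=1,2.\end{cases}$$
The derivative of $\tau$ along the oriented primitive vector of an edge is a
linear function of its normal. This function takes the values $d,p,-p'$ on
$\nu_b,\nu_l,\nu_{l+1}$. Hence $d-p'=qp$. Since $0<d<p+p'$ and $p'\leq p$, we have
$|d-p'|<p$. The integer $q$ is therefore zero.

It follows that $p'=d>0$, so $E_{l+1}=E'_{l'}$. It also follows that $E_b$ and
$E'_{l'}$ have opposite normals, so they are sections of a ruling of $M$. One
fibre of this ruling is supported on the string
$$\Gamma=(E_{b-1},\dots,E_1,E'_1,\dots,E'_{l'-1}).$$
In particular, $\Gamma$ is nonempty and is not negative definite.

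Suppose that $l'=1$, or that the second arc has a negative saddle. By Lemma
\ref{shape}, the self-intersections along $\Gamma$ are then a nonempty string of
numbers $\leq-3$, followed by nothing, by $-1$, or by $-1,-2$. Contracting this
tail leaves a string whose last entry is $\leq-1$ and whose other entries are
$\leq-3$. Such a string is negative definite, which is a contradiction.

So $l'\geq2$ and the second arc has no negative saddle. Then $E_1'$ is a component
of a fibre and $(E_1')^2\geq0$. Hence $(E_1')^2=0$. \QED

\subsection{The minimum is a curve}

\begin{prop}\label{curve}
The set $M_+$ is also a curve, and $\tau$ has no saddles.
\end{prop}

\NI{\it Proof.} By Proposition \ref{point}, $S=M_-$ is a curve. So $T$ is a
circle, $\phi_-=1$, and every chain has $m_1=1$. If $M_+$ is a curve, then every
chain is free, and Corollary \ref{free} shows that there are no chains.

It remains to exclude the case where $M_+$ is a point. Let its weights be
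$-p,-p'$. Since $\tau$ is a Morse-Bott function with even indices, both $S$ and
$M_+$ have the same fundamental group as $M$. So $S$ is rational. Lemma
\ref{weights}(3) gives $c_1(M)\cdot S<0$, and hence $S^2\leq-3$ by adjunction.
Comparing the first and last slopes of $V$, we get
\begin{equation}\label{dh2}
\sum_{\text{saddles}}\frac1{mm'}=-S^2+\frac1{pp'}>3.
\end{equation}

A free chain contributes $\frac13+\frac16+\frac12=1$ to this sum. Any other chain
contributes less than $1$. Indeed, its weights first increase from $1$ by steps of
at least $2$, which contributes less than $\frac12$. They then decrease to
$m_l\geq2$, which also contributes less than $\frac12$. There is at most one such
chain for each of the numbers $p,p'$ that exceeds $1$.

Let $N$ be the number of free chains. By \eqref{dh2}, we have $N\geq4$ if
$p=p'=1$, $N\geq3$ if exactly one of $p,p'$ equals $1$, and $N\geq2$ otherwise. In
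every case
\begin{equation}\label{sixteen}
pp'N^2\geq16.
\end{equation}

Since free chains exist, $c=1$. The two positive saddles of a free chain lie on
the levels $t_1<t_2$ where $\phi=-1$. These are the positive roots of
$t^3-12t+K$, so $t_1^2+t_1t_2+t_2^2=12$. Therefore
$$(t_1+3t_2)^2-64=\tfrac13(t_2-t_1)(13t_1+11t_2)>0.$$
Computing $V$ downwards from $t_+$, we find
$$0<V(0)=\frac{t_+}{pp'}-\sum_{\text{positive saddles }x}\frac{\tau(x)}{mm'}
\leq\frac{t_+}{pp'}-N\left(\frac{t_1}6+\frac{t_2}2\right)
<\frac{t_+}{pp'}-\frac{4N}3.$$
On the other hand, $t_+^2<12\phi_+=12(p+p')\leq24pp'$. Together these give
$pp'N^2<27/2$, which contradicts \eqref{sixteen}. \QED

\subsection{The classification}\

We use two known results. The first is LeBrun's theorem \cite{le1}: an Einstein
Hermitian metric on a compact complex surface is either K\"ahler, or homothetic to
the Page metric on the blow-up of $\p_2$ at one point, or homothetic to the
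Chen-LeBrun-Weber metric on the blow-up of $\p_2$ at two distinct points. The
second is the uniqueness theorem \cite{bb}: two extremal metrics in the same
K\"ahler class on a compact manifold differ by a holomorphic automorphism.

\begin{thm}\label{scales}
Let $\tau$ be an Einstein scale on a compact K\"ahler surface $(M,J,g)$. Up to
scale and biholomorphic isometry, one of the following holds.
\begin{enumerate}
\item $\tau$ has no zero, and $\tau^{-2}g$ is the Page metric or the
Chen-LeBrun-Weber metric.
\item $\tau$ is a multiple of $s$, and $(M,g)=(\p(\OO\oplus\LL),g_\LL)$ with
$\deg\LL>\max(0,\chi(\Sigma))$.
\item $M=\p(\OO\oplus\LL)$ with $\deg\LL=0>\chi(\Sigma)$, and $g$ is locally the
product of a hyperbolic plane and a sphere of opposite curvature.
\end{enumerate}
\end{thm}

\NI{\it Proof.} If $\tau$ has no zero, then $\tau^{-2}g$ is Einstein and Hermitian
but not K\"ahler, and LeBrun's theorem gives (1).

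Otherwise, Propositions \ref{point} and \ref{curve} show that the only critical
points of $\tau$ are the two curves $M_\pm$. The closures of the $\C^*$-orbits
then make $M$ a $\p_1$-bundle over $\Sigma=M_-$, with two disjoint sections
$M_\pm$. So $M=\p(\OO\oplus\LL)$, where $\LL$ is the normal bundle of $M_+$. Let
$k=\deg\LL$. Then $M_\pm^2=\pm k$ and $c_1(M)\cdot M_\pm=\chi\pm k$, and the
Duistermaat-Heckman function $V$ is affine with slope $k$.

Parts (1) and (3) of Lemma \ref{weights}, applied to $M_\pm$, are now exactly the
equations \eqref{adm}. So $(K,t_\pm,V)$ are admissible data. The metric
\eqref{ansatz} built from them is extremal by Proposition \ref{model}. It gives the
same areas as $g$ to the fibres and to $M_\pm$, so it lies in the same K\"ahler
class. By the uniqueness theorem the two metrics differ by an automorphism.
Proposition \ref{data} now gives (2) if $c=1$, and (3) if $c=0$. \QED

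\NI{\it Proof of the Main Theorem.} Let $g$ be Bach-flat. If $s$ is constant, then
Theorem \ref{derd} says that $s=0$ or $g$ is Einstein. If $s$ is not constant, it
is an Einstein scale, and we are in case (1) or (2) of Theorem \ref{scales}.

Conversely, K\"ahler-Einstein and scalar-flat K\"ahler metrics are Bach-flat by
Theorem \ref{derd}. So is any metric conformal to an Einstein metric, and so is
$g_\LL$ by Section 3. \QED

\subsection{Surfaces with odd first Betti number}\

These surfaces have no K\"ahler metrics, but one can ask the same question about
locally conformally K\"ahler metrics, since the vanishing of the Bach tensor is
conformally invariant. When $b_1$ is even, such a metric is globally conformal to
a K\"ahler metric \cite{va}, and the Main Theorem applies. When $b_1$ is odd, only
the analogue of case (2) remains.

\begin{thm}\label{odd}
On a compact complex surface $M$ with odd first Betti number, a locally
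conformally K\"ahler metric is Bach-flat if and only if it is locally conformal to
scalar-flat K\"ahler metrics.
\end{thm}

\NI{\it Proof.} The if part follows from Theorem \ref{derd}. For the converse,
note that the pull-back of the metric to the universal cover is conformal to a
K\"ahler metric $g$. The deck transformations act on $g$ by homotheties, and they
are not all isometries because $M$ is not K\"ahler.

Suppose $s\not\equiv0$. The function $s$ is rescaled by the homotheties, so it is
not constant, and it is an Einstein scale with $c=1$. The constant $\kappa$ is
also rescaled, so $\kappa=0$. By Lemma \ref{const}, $s$ has isolated zeros and
does not change sign. Away from the zeros,
\begin{equation}\label{lap}
6\Delta s=12\,s^{-1}|ds|^2-s^2.
\end{equation}

If $s\leq0$, then $\Delta s<0$ away from the zeros. But the $3$-form $*ds$ is
invariant under the deck transformations and descends to $M$. This contradicts
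Stokes' theorem.

If $s\geq0$, consider the closed $(1,1)$-form
$\eta=\rho+2i\partial\bar\partial\log s$. It descends to the complement of a
finite set in $M$. By \eqref{ein} and \eqref{lap},
$$\eta=\frac s6\,\omega+\frac{|ds|^2\omega-2i\,\partial s\wedge\bar\partial s}{s^2}>0.$$
Near each omitted point, $\eta=i\partial\bar\partial u$ with $u\to-\infty$ at that
point. Replace $u$ there by $f(u)$, where $f$ is smooth, convex and nondecreasing,
constant near $-\infty$, and equal to the identity on $[-C,\infty)$ for a large
$C$. This gives a smooth closed semipositive $(1,1)$-form on $M$ with positive
square. No such form exists when $b_1$ is odd, because the intersection form is
then negative definite on real $(1,1)$-classes \cite[Chapter IV]{bpv}. Hence
$s\equiv0$. \QED

\subsection{Blown-up surfaces and deformation classes}

\begin{cor}\label{nonminimal}
Let $M$ be a compact complex surface that is neither minimal nor del Pezzo. Then
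every Bach-flat K\"ahler metric on $M$ is scalar-flat.
\end{cor}

\NI{\it Proof.} A K\"ahler-Einstein surface is minimal or del Pezzo. The surfaces
in case (3) of the Main Theorem are del Pezzo. Those in case (4) are minimal,
since $\deg\LL\geq3$ when $\Sigma=\p_1$. \QED

\begin{cor}
A rational surface is deformation equivalent to a surface with a Bach-flat
K\"ahler metric if and only if it is not deformation equivalent to the blow-up of
$\p_2$ at nine points.
\end{cor}

\NI{\it Proof.} Every rational surface is deformation equivalent to
$\p_1\times\p_1$ or to a blow-up of $\p_2$ at $n\geq0$ points. There are
K\"ahler-Einstein metrics on $\p_2$ and $\p_1\times\p_1$, and on suitable blow-ups
with $3\leq n\leq8$ \cite{ty}. For $n=1,2$ we have case (3) of the Main Theorem.
For $n\geq10$, suitable blow-ups carry scalar-flat K\"ahler metrics \cite{rs}.

A surface in the class with $n=9$ is nonminimal and has $c_1^2=0$. By Corollary
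\ref{nonminimal}, a Bach-flat K\"ahler metric on it would be scalar-flat. Its
Ricci form would then be anti-self-dual, and $c_1^2=0$ would force it to vanish.
This is impossible, since $c_1$ is nonzero on a $(-1)$-curve. \QED

\section{Remarks}

The Main Theorem lists all the Bach-flat K\"ahler metrics of nonconstant scalar
curvature. It does not decide which surfaces carry K\"ahler-Einstein or
scalar-flat K\"ahler metrics, and these are separate existence problems. It does
show that the extremal metrics in Shu's theorem usually cannot be improved by
moving the K\"ahler class. On a surface as in Corollary \ref{nonminimal}, the
Calabi functional has no critical point among all K\"ahler metrics except where it
vanishes.

The smoothness of $M$ is essential. It enters through the integrality of the
self-intersection numbers in Lemma \ref{shape} and Propositions \ref{point} and
\ref{curve}. On toric orbifolds, Apostolov, Calderbank and Gauduchon \cite{acg}
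have found infinite families of Bach-flat K\"ahler metrics that are not given by
the Calabi ansatz. Lemma \ref{weights} remains valid on orbifolds, but we do not
know a classification in that setting.

\end{document}
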